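# Mock Heegner points and the Birch–Swinnerton-Dyer conjecture in Kummer towers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Coates–Fukaya–Kato–Sujatha and V. Dokchitser predicted that certain elliptic curves have rank exactly $n$ over $\mathbb Q(m^{1/p^n})$ for every $n$. Darmon and Tian reduced this to a nonvanishing conjecture. We prove that conjecture for semistable curves under explicit conditions on the bottom layer of the tower. It follows that the rank part of the Birch–Swinnerton-Dyer conjecture holds, and that Ш is finite, over every number field in the tower.

## 1. Introduction

Let $E/\mathbb Q$ be an elliptic curve of conductor $N$ and minimal discriminant $\Delta_E$. Let $p$ be an odd prime and $m>1$ an integer that is not a $p$-th power. Put
$$K_n=\mathbb Q(\mu_{p^n}),\qquad F_n=K_n\cap\mathbb R,\qquad L_n=K_n(m^{1/p^n}),\qquad L_\infty=\bigcup L_n .$$
Let $\rho_n$ be the representation of $\mathrm{Gal}(L_n/\mathbb Q)$ induced from a faithful character of $\mathrm{Gal}(L_n/K_n)$. It is irreducible of dimension $p^{n-1}(p-1)$. Every irreducible Artin representation of $\mathrm{Gal}(L_\infty/\mathbb Q)$ is a Dirichlet character $\eta$ or a twist $\rho_n\otimes\eta$. The corresponding twisted $L$-functions of $E$ are entire [Do, DD].

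### Previous results

Suppose that $E$ is ordinary at $p$, that its $p^\infty$-Selmer group over $\mathbb Q(\mu_{p^\infty})$ vanishes, and that $m$ is a prime of multiplicative reduction inert in that field.

- Root numbers force $L(E,\rho_n,1)=0$ for all $n$ [Do]. The Selmer group has corank $n$ over $\mathbb Q(m^{1/p^n})$ and $p^n-1$ over $L_n$ [CFKS].
- Darmon and Tian [DT] showed that these are the Mordell–Weil ranks *if* every $L(E,\rho_n,s)$ has a simple zero at $s=1$, as is conjectured. See [DL] for further conditional results and [DD] for computations with $n=1$.

The Selmer converse and the exact BSD formula announced in 2026 [OA] concern elliptic curves over $\mathbb Q$, and do not apply to the twists $\rho_n$. To my knowledge, the simple-zero conjecture was not known for all $n$ in any example.

### New results

We assume the following.

- **(H1)** $E$ is semistable, $p\nmid N$, and $a_p\not\equiv0,1\pmod p$.
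- **(H2)** $p\nmid\operatorname{ord}_\ell\Delta_E$ for every $\ell\mid N$.
- **(H3)** If $a_p\equiv-1\pmod p$, then $E[p]$ is not a direct sum of two characters of $G_{\mathbb Q_p}$.
- **(H4)** $E/K_1$ has root number $+1$, and $p\nmid\mathcal L(E,p)$.

The integer $\mathcal L(E,p)$ is the finite sum (1) below. It is Gross's algebraic square root of $L(E/K_1,1)$.

Call $m$ *admissible* if both of the following hold:

- some prime $q\mid N$ generates $(\mathbb Z/p^2)^\times$ and satisfies $p\nmid\operatorname{ord}_q m$;
- every prime $\ell\mid m$ other than $p$ and $q$ satisfies $\ell\nmid N$ and $p\nmid\#E(\mathbb F_\ell(\mu_p))$.

**Theorem A.** *Assume (H1)–(H4) and let $m$ be admissible. Then $L(E,\rho_n,s)$ has a simple zero at $s=1$ for every $n\ge1$. For every number field $M\subset L_\infty$, the group* Ш$(E/M)$ *is finite and*
$$\operatorname{rank}E(M)=\operatorname{ord}_{s=1}L(E/M,s).$$
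*This number is $n$ for $M=\mathbb Q(m^{1/p^n})$, and $p^n-1$ for $M=L_n$.*

**Theorem B.** *Let $p=3$ and assume (H1) and (H2). Then (H3) holds if $\Delta_E\not\equiv\pm1\pmod 9$. Also (H4) holds if*
$$\sqrt3\,L(E/\mathbb Q(\mu_3),1)\Big/\int_{E(\mathbb C)}|\omega\wedge\bar\omega|$$
*is a $3$-adic unit, where $\omega$ is a Néron differential.*

**Corollary C.** *For every $n\ge 0$, each of the following has algebraic and analytic rank $n$ and finite Tate–Shafarevich group:*

1. *$y^2+y=x^3-x^2$ over $\mathbb Q(11^{1/3^n})$;*
2. *$y^2+xy=x^3+x$ over $\mathbb Q(3^{1/5^n})$.*

We do not treat additive reduction or the local cases excluded by (H1)–(H3). For $p\ge5$ we use the finite check (H4) in place of the Selmer hypothesis, and we do not prove that the latter implies it.

### Method

The starting point is the idea of Gunri, Jha and Majumdar [GJM], which builds on Dasgupta–Voight [DV]. To show that a mock Heegner point over a Kummer extension is nontorsion, they reduce it at a totally ramified prime. There the trace collapses to a multiple of a CM point of smaller conductor, which can be computed once for the whole family.

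We apply this at $q$, on a Shimura curve over $F_n$. Since $q$ is a bad prime, we read the reduction through the valuation on the Tate curve, as Bertolini, Darmon and Edixhoven do in [BD]. The trace collapses to $p^{-n}$ times a toric period over $F_n$.

The main difficulty is to show that this period is prime to $p$ for every $n$. We compare it with the period over $F_1$ by Smith theory, in the spirit of Treumann–Venkatesh [TV]. This requires knowing that the mod $p$ eigenform over $F_n$ does not vanish on the Galois-fixed locus. We prove that by an equivariant form of the Taylor–Wiles method.

## 2. Notation

Assume (H1)–(H3), and that $E/K_1$ has root number $+1$. Fix $n$ and write $F=F_n$, $K=K_n$, $L=L_n$. Let $\Gamma=\mathrm{Gal}(F/F_1)$, a cyclic $p$-group. Objects over $F_1$ carry a subscript $1$.

Let $\mathfrak p$ be the prime of $F$ above $p$, with completed ring $O_{\mathfrak p}$, uniformizer $\varpi$ and residue field $\mathbb F_p$. Let $\alpha\in\mathbb Z_p^\times$ be the unit root of $X^2-a_pX+p$. Write $a_v$ for the Frobenius traces of $E$, $\varepsilon$ for the cyclotomic character, and $\bar\rho=E[p]$.

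**Lemma 2.1.** *$\bar\rho(G_K)=\mathrm{SL}_2(\mathbb F_p)$.*

*Proof.* If $\bar\rho$ were reducible over $\mathbb Q$, semistability would give $\bar\rho^{ss}=1\oplus\bar\varepsilon$ [Se, §5.4], and so $a_p\equiv1$. By (H2) the image contains a transvection. Hence $\bar\rho(G_{\mathbb Q})=\mathrm{GL}_2(\mathbb F_p)$, whose commutator subgroup is $\mathrm{SL}_2(\mathbb F_p)$. ∎

Write $NO_{F_1}=\mathfrak n^+\mathfrak n^-$, where the primes of $\mathfrak n^+$ split in $K_1$ and those of $\mathfrak n^-$ are inert. The root number condition says that there is a totally definite quaternion algebra $D_1/F_1$ of discriminant $\mathfrak n^-$. Fix an embedding $K_1\subset D_1$, an Eichler order $R_1\supset O_{K_1}$ of level $\mathfrak n^+$, and an isomorphism $R_{1,\mathfrak p_1}\cong M_2(O_{\mathfrak p_1})$.

The extension $F/F_1$ has odd degree and is unramified at $N$. So $D=D_1\otimes F$ has discriminant $\mathfrak n^-O_F$, and $R=R_1\otimes O_F$ is an Eichler order of level $\mathfrak n^+O_F$.

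Let $T\subset G$ be the $F_1$-groups $K_1^\times/F_1^\times\subset D_1^\times/F_1^\times$. Let $\mathbb A$ be the finite adeles of $F$. For a compact subgroup $\mathcal U\subset G(\mathbb A)$ put
$$X(\mathcal U)=G(F)\backslash G(\mathbb A)/\mathcal U .$$
Let $\mathcal U^p$ be the image of the prime-to-$p$ part of $\widehat R^\times$. Let $\mathcal N\subset I\subset\mathrm{PGL}_2(O_{\mathfrak p})$ be the upper unipotent subgroup and the Iwahori subgroup.

Let $\phi$ be the newform on $X_1(\mathcal U_1^p\,\mathrm{PGL}_2(O_{\mathfrak p_1}))$ attached to $E/F_1$ by base change and Jacquet–Langlands. Scale it to have coprime integer values, and define
$$\mathcal L(E,p)=\frac1p\sum_{\tau\in \mathrm{Cl}(K_1)/\mathrm{Cl}(F_1)}\phi(\tau).\tag{1}$$
Formula (4) below shows that this is an integer.

Besides the Hecke operators $T_v$, we use
$$(U_y\psi)(x)=\sum_{b\in O_{\mathfrak p}/y}\psi\left(x\begin{pmatrix}y&b\\0&1\end{pmatrix}\right)\qquad(0\ne y\in O_{\mathfrak p}).$$
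Identify $G(F_{\mathfrak p})/I$ with the oriented edges $e$ of the Bruhat–Tits tree, so that $xI$ has terminus $x\,\mathrm{PGL}_2(O_{\mathfrak p})$. Write $o(e)$ and $t(e)$ for the origin and terminus. Then $U_\varpi$ sums over the edges that continue a given edge without backtracking.

An *ordinary eigenform* is a function $\psi:X(\mathcal U^pI)\to\mathbb F_p$ with $U_\varpi\psi=\alpha\psi$ and $T_v\psi=a_v\psi$ for all $v\nmid Np$. A nonzero one, $\psi_n$, exists: stabilize the newform of $E/F$ at $\mathfrak p$, scale it to be primitive, and reduce modulo $p$.

## 3. An equivariant Taylor–Wiles argument

**Theorem 3.1.**

(a) *The ordinary eigenforms form a line. In particular the $p$-group $\Gamma$ fixes $\psi_n$.*

(b) *There is a $\Gamma$-fixed point of $X(\mathcal U^p\mathcal N)$ at which $\psi_n$ is nonzero.*

In the proof, $\mathbb F=\mathbb F_{p^2}$, $\mathcal O=W(\mathbb F)$ and $\mathrm{ad}=\mathrm{ad}^0\bar\rho\otimes\mathbb F$.

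### Step 1. Auxiliary primes over $F_1$

At $p$, the representation $\bar\rho$ has an unramified quotient $u$ with $u(\mathrm{Frob})=a_p$, and a subcharacter $\bar\varepsilon u^{-1}$. Let $\mathfrak b\subset\mathrm{ad}$ be the corresponding Borel subalgebra. The character $\bar\varepsilon$ remains ramified over $F_{\mathfrak p}$, so
$$H^0(F_{\mathfrak p},\mathrm{ad}/\mathfrak b)=0.\tag{2}$$

The Tate dual of $\mathfrak b$ is $\bar\rho\otimes u$, an extension of $u^2$ by $\bar\varepsilon$. It has no invariants over $F_{1,\mathfrak p_1}$, by (H3) and because $d_1=[F_1:\mathbb Q]$ is prime to $p$. Hence $H^2(F_{1,\mathfrak p_1},\mathfrak b)=0$. By (2) and the local Euler characteristic formula, $H^1(F_{1,\mathfrak p_1},\mathfrak b)$ is a subspace of $H^1(F_{1,\mathfrak p_1},\mathrm{ad})$ of dimension $h^0(F_{1,\mathfrak p_1},\mathrm{ad})+2d_1$.

For a finite set $Q$ of primes of $F_1$ not dividing $Np$, let $H_Q\subset H^1(F_1,\mathrm{ad})$ consist of the classes that are unramified outside $Q\cup\{\mathfrak p_1\}$ and lie in this subspace at $\mathfrak p_1$.

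We use the standard existence theorem for Taylor–Wiles primes [DDT, Thm. 2.49; Ki, Prop. 3.2.5]. Its hypotheses hold by Lemma 2.1. For $p=5$ the projective image of $G_{F_1}$ is $\mathrm{PSL}_2(\mathbb F_5)$, so the exceptional case does not occur. The theorem gives an integer $r$ and, for each $k\geq n$, a set $Q_{1,k}$ of $r$ primes such that:

- each $v\in Q_{1,k}$ has $\mathrm Nv\equiv1\pmod{p^k}$, and $\bar\rho(\mathrm{Frob}_v)$ has distinct eigenvalues $\alpha_v^{\pm1}$;
- the dual Selmer group of $H_{Q_{1,k}}$ vanishes.

The Greenberg–Wiles formula then gives
$$\dim H_{Q_{1,k}}=2d_1-d_1+r=:g_1.\tag{3}$$
The primes of $Q_{1,k}$ split completely in $F$. Let $Q_k$ be the set of primes of $F$ above them, and choose $\alpha_v$ constant on $\Gamma$-orbits. Put
$$g=|\Gamma|\,g_1=[F:\mathbb Q]+|Q_k|.$$

### Step 2. Hecke modules

Choose increasing integers $c_k$ with $1+\mathfrak p^{c_k}\subset(1+\mathfrak p)^{p^k}$. Define a $\Gamma$-stable level $\mathcal U_k\subset\mathcal U^pI$ by imposing these conditions on $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$:

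- at $\mathfrak p$: $c\in\mathfrak p^{c_k}$ and $a/d\in(1+\mathfrak p)^{p^k}$;
- at $v\in Q_k$: $c\in v$, and $a/d$ is a $p^k$-th power modulo $v$.

Since $\mu_p\not\subset F_{\mathfrak p}$, we have $1+\mathfrak p\cong\mathbb Z_p^{[F:\mathbb Q]}$. So the diamond operators give an action on $X(\mathcal U_k)$ of
$$\Delta_k=\Big((1+\mathfrak p)\times\prod_{v\in Q_k}(O_F/v)^\times\Big)\otimes\mathbb Z/p^k\cong(\mathbb Z/p^k)^g .$$

This action is free for large $k$. Otherwise the finite stabilizers in $G(F)$ would give elements of order $p$ in $\mathrm{PGL}_2(O_{\mathfrak p})$ with $c\to0$. A limit point would be triangular, with eigenvalue ratio a primitive $p$-th root of unity in $F_{\mathfrak p}$. From now on $k$ is large.

The following commuting operators act by transposition on $\mathcal O[X(\mathcal U_k)]$: the $T_v$ for $v\nmid Np$ with $v\notin Q_k$, the $U_y$ at $\mathfrak p$, and the analogous $U_y$ at each $v\in Q_k$. Let $\mathfrak m$ be the maximal ideal at which they take the values $a_v$, $\alpha^{\operatorname{ord}y}$ and $\alpha_v^{\operatorname{ord}y}$ in $\mathbb F$.

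Let $M_k$ be the localization at $\mathfrak m$, and let $\mathbb T_k\subset\mathrm{End}(M_k)$ be the $\mathcal O$-algebra generated by these operators. The group $\Gamma$ acts compatibly on both. The module $M_k$ is free over $\mathcal O[\Delta_k]$.

View an ordinary eigenform $\psi$ as a functional on $\mathcal O[X(\mathcal U_k)]$. We claim:

$(\ast)$ *If $\psi\neq0$, then $\psi|_{M_k}$ is nonzero and kills $\mathfrak mM_k$.*

Indeed, on the tree at $v\in Q_k$, the $\alpha_v$-component of $\psi$ is a nonzero multiple of the eigenfunction $e\mapsto\psi(t(e))-\alpha_v^{-1}\psi(o(e))$. Summing this over the edges with a given terminus returns $(1-\alpha_v^{-2})\psi\ne0$. Applying this at each $v\in Q_k$ proves $(\ast)$.

Each automorphic representation $\pi$ occurring in $M_k\otimes\overline{\mathbb Q}_p$ is cuspidal, by Lemma 2.1. It contributes exactly one dimension, for the following local reasons.

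- At $v\mid N$, the representation $\bar\rho$ is ramified by (H2). So $\pi_v$ corresponds to an unramified twist of Steinberg, and its fixed space is a line.
- At $v\in Q_k$, the representation $\pi_v$ is a principal series because $\alpha_v\ne\pm1$. Just one of the two characters of its Jacquet module belongs to $\mathfrak m$.
- At $\mathfrak p$, the ordinary part injects into the Jacquet module. If that module has dimension two, the two eigenvalues of $U_\varpi$ have product $p$, so only one is a unit.

Thus $\mathbb T_k$ is reduced and $M_k[1/p]$ is free of rank one over $\mathbb T_k[1/p]$.

If $\Delta_k$ acts trivially on the line of $\pi$, then $\pi$ is unramified at $Q_k$ and has an $I$-fixed vector. Only finitely many $\pi$ have level $\mathcal U^pI$. Hence the $\mathcal O[\Delta_k]$-rank of $M_k$ is at most some $r_0$ independent of $k$.

### Step 3. Generators permuted by $\Gamma$

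By [Ca2, Ta, Ca3] there is a lift $\rho:G_F\to\mathrm{GL}_2(\mathbb T_k)$ of $\bar\rho$ with determinant $\varepsilon$. It is unramified outside $NpQ_k$ and satisfies $\operatorname{tr}\rho(\mathrm{Frob}_v)=T_v$.

For $v\in Q_k\cup\{\mathfrak p\}$, let $\kappa_v$ be the character of $G_{F_v}$ that corresponds to $y\mapsto U_y$ under local class field theory. Local–global compatibility (at $\mathfrak p$, the theorem of Wiles [Wi] applied to a twist) gives the following for each $\pi$, and hence over $\mathbb T_k$.

- For $v\mid N$, inertia acts unipotently through $\mathbb Z_p(1)$.
- For $v\in Q_k\cup\{\mathfrak p\}$, the trace of $\rho$ on $G_{F_v}$ is $\kappa_v+\varepsilon\kappa_v^{-1}$.
- For $\sigma,\tau\in G_{F_{\mathfrak p}}$, we have $(\rho(\sigma)-\varepsilon\kappa_{\mathfrak p}^{-1}(\sigma))(\rho(\tau)-\kappa_{\mathfrak p}(\tau))=0$.

The characters $\kappa_v$ and $\varepsilon\kappa_v^{-1}$ are residually distinct. So the last identity makes $\rho|_{G_{F_{\mathfrak p}}}$ triangular over $\mathbb T_k$.

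A tangent vector $\theta:\mathbb T_k\to\mathbb F[t]/t^2$ gives a class $c_\theta\in H^1(F,\mathrm{ad})$. If $\theta$ is constant on the $T_v$, then it is constant on all traces. By residual distinctness it is then constant on the values of the $\kappa_v$, so it is trivial. Therefore $\theta\mapsto c_\theta$ is injective, and *the $T_v$ generate $\mathbb T_k$*.

The class $c_\theta$ dies in $H^1(F_{\mathfrak p},\mathrm{ad}/\mathfrak b)$. It is also unramified at each $v\mid N$. Indeed, a generator of $\mathbb Z_p(1)$ acts by a residually nonscalar matrix with characteristic polynomial $(X-1)^2$, and such a matrix is conjugate to the companion matrix.

Suppose that $\theta$ is $\Gamma$-invariant. Deformations are determined by their traces, so $c_\theta$ is invariant. Since $H^0(F,\mathrm{ad})=0$, it comes from a unique class over $F_1$. That class lies in $H_{Q_{1,k}}$: away from $p$ because $F/F_1$ is unramified there, and at $p$ by (2) and inflation–restriction.

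By (3), the $\Gamma$-coinvariants of $\mathfrak m/(\mathfrak m^2,p)$ therefore have dimension at most $g_1$. As $\mathbb F[\Gamma]$ is local, Nakayama's lemma gives a $\Gamma$-equivariant surjection
$$P=\mathcal O[[X_{i,\gamma}:1\le i\le g_1,\ \gamma\in\Gamma]]\twoheadrightarrow\mathbb T_k ,$$
where $\Gamma$ permutes the $g$ variables. Call its kernel $J_k$.

Brochard's theorem [Br, Thm. 1.1] says the following. Let $A\to B$ be a local map of Noetherian local rings with $\operatorname{edim}B\le\operatorname{edim}A$, and let $M\neq0$ be a finite $B$-module that is $A$-flat. Then $B$ is $A$-flat and $M$ is $B$-free.

Take $A=\mathcal O[\Delta_k]$, which has embedding dimension $g+1$. We find that $M_k$ is free of rank one over $\mathbb T_k$, and that $\mathbb T_k$ is free of rank at most $r_0$ over $\mathcal O[\Delta_k]$. With $(\ast)$, this proves (a).

### Step 4. Almost invariant generators

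We need two facts about $P$.

*(i) If $f_k\in J_k$ and $f_k\to f$ in $P$ along a subsequence, then $f=0$.*

Suppose $f\ne0$. Then $\operatorname{length}P/(f,\mathfrak m_P^j)\le Cj^g$ for some $C$ and all $j$. For fixed $j$ and large $k$ in the subsequence, the same bound holds for $\mathbb T_k/\mathfrak m^j$.

On the other hand $\mathfrak m^{r_0}\subset\mathfrak m_A\mathbb T_k$, with $A=\mathcal O[\Delta_k]$. So for $k\ge i$,
$$\operatorname{length}\mathbb T_k/\mathfrak m^{r_0i}\ge\operatorname{length}A/\mathfrak m_A^i=\binom{i+g}{g+1}.$$
For large $i$ this exceeds $C(r_0i)^g$, a contradiction.

*(ii) $H^1(\Gamma,P^\times)=0$.*

Let $\mathfrak a$ be the ideal generated by the variables, so that $P^\times=\mathcal O^\times\times(1+\mathfrak a)$. We have $\mathrm{Hom}(\Gamma,\mathcal O^\times)=0$. Each quotient $(1+\mathfrak a^j)/(1+\mathfrak a^{j+1})$ is a free $\mathcal O$-module with a basis of monomials permuted by $\Gamma$. Its $H^1$ vanishes by Shapiro's lemma. Successive approximation proves (ii).

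Now let $\sigma$ generate $\Gamma$ and let $m_k$ generate $M_k$. Write $\sigma m_k=u_km_k$ with $u_k\in P^\times$. Then $\prod_\gamma\gamma(u_k)-1\in J_k$.

By compactness, $u_k\to u_\infty$ along a subsequence. By (i), $u_\infty$ has norm $1$. By (ii), $u_\infty=w/\sigma(w)$ for some $w\in P^\times$. Hence for each $j$, the generator $wm_k$ is $\Gamma$-invariant modulo $\mathfrak m^jM_k$ for arbitrarily large $k$.

### Step 5. A fixed point

Fix $l$. Put $X'=X(\mathcal U^p\,\mathcal U_{l,\mathfrak p})$ and $j=|X'|$. For $k\ge l$, the pushforward $M_k\to\mathbb F[X']$ commutes with $\Gamma$ and with the $T_v$, which generate $\mathbb T_k$. Its image has length at most $j$, so it kills $\mathfrak m^jM_k$.

By Step 4 and $(\ast)$, there is thus a $\Gamma$-invariant element of $\mathbb F[X']$ on which $\psi_n$ is nonzero. Nontrivial $\Gamma$-orbits contribute zero to this value. So $\psi_n$ is nonzero at some fixed point of $X'$.

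As $l$ varies, such fixed points form an inverse system of nonempty finite sets. Since $\bigcap_l\mathcal U_{l,\mathfrak p}=\mathcal N$, a point of the inverse limit proves (b). ∎

## 4. Toric periods in the tower

We use the following form of Smith's principle.

**(S)** *Let $\mu$ be a $\Gamma$-invariant $\mathbb F_p$-valued measure on an inverse limit of finite $\Gamma$-sets. Then every $\Gamma$-stable compact open set without fixed points has measure zero.*

Indeed, by compactness such a set is pulled back from a fixed-point-free subset at some finite level. All orbits in that subset have size divisible by $p$.

**Theorem 4.1.** *The restriction of $\psi_n$ to $G(\mathbb A_1)$ equals $c\,\psi_1$ for some $c\in\mathbb F_p^\times$.*

*Proof.* For $x\in G(\mathbb A_1)$ define
$$\mu_x(b+yO_{\mathfrak p})=\alpha^{-\operatorname{ord}y}\,\psi_n\left(x\begin{pmatrix}y&b\\0&1\end{pmatrix}\right).$$
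Since $U_\varpi\psi_n=\alpha\psi_n$, this is a $\Gamma$-invariant measure on $F_{\mathfrak p}$.

*The restriction is nonzero.* Take the fixed point of Theorem 3.1(b). The group $G(F)$ acts freely on $G(\mathbb A)/\mathcal U^p\mathcal N$, because its stabilizers are finite and embed in $\mathcal N$. Also $H^1(\Gamma,G(F))$ is trivial, because an extension of odd degree is injective on the $2$-torsion of Brauer groups. So the point lifts to a fixed point of $G(\mathbb A)/\mathcal U^p\mathcal N$.

Away from $p$, the local coset spaces are sets of vertices, sets of oriented edges, or $\mathbb Z/2$. Their fixed points come from $F_1$, since $F/F_1$ is unramified there. At $\mathfrak p$ we apply additive Hilbert 90. The point is therefore represented by $x\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$, where $x\in G(\mathbb A_1)$ and the ball $b+O_{\mathfrak p}$ is $\Gamma$-stable.

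This ball has nonzero $\mu_x$-measure. By (S) it meets $F_{1,\mathfrak p_1}$, so we may take $b\in F_{1,\mathfrak p_1}$.

*The restriction is an ordinary eigenform.* It has level $\mathcal U_1^pI_1$. By (S),
$$\psi_n(x)=\mu_x(O_{\mathfrak p})=\sum_{b\in O_{\mathfrak p_1}/\varpi_1}\mu_x(b+\varpi_1O_{\mathfrak p}).$$
So its $U_{\varpi_1}$-eigenvalue is $\alpha^{|\Gamma|}=\alpha$ in $\mathbb F_p$.

Let $v\nmid Np$ be a prime of $F_1$. The value $(\prod_{w\mid v}T_w)\psi_n(x)$ is a sum over tuples of neighbouring vertices. The fixed tuples are the neighbours in the tree of $F_{1,v}$, and the other orbits contribute zero. So the $T_v$-eigenvalue is $\prod_{w\mid v}a_w=a_v^{|\Gamma|}=a_v$ in $\mathbb F_p$.

Theorem 3.1(a) for $n=1$ now finishes the proof. ∎

The extension $K_{\mathfrak p}/F_{\mathfrak p}$ is ramified. So $T(F_{\mathfrak p})$ fixes exactly one point of the tree, the midpoint of an edge. It acts simply transitively on the boundary $\mathbb P^1(F_{\mathfrak p})$. Let $\mathcal E_s$ be the set of outward-pointing edges whose terminus is at distance $s+\frac12$ from the fixed point. Then $\varprojlim\mathcal E_s=\mathbb P^1(F_{\mathfrak p})$.

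Let $\mathcal J=T(\mathbb A^p)/(T(\mathbb A^p)\cap\mathcal U^p)$. This is the group of prime-to-$p$ ideals of $K$ modulo those of $F$. The kernel of $T(F)\to\mathcal J$ is identified with $\mu_{2p^n}$ by $z\mapsto z/\bar z$. As this kernel is finite, $T(F)$ acts freely on $\mathcal J\times\mathcal E_s$ for large $s$. For such $s$ put
$$Z_s=T(F)\backslash(\mathcal J\times\mathcal E_s).$$
The functions $\alpha^{-s}\psi_n$ on the finite sets $Z_s$ define a $\Gamma$-invariant measure on $Z=\varprojlim Z_s$. Its total mass is
$$\mathcal P_n=\alpha^{-s}\sum_{z\in Z_s}\psi_n(z)\in\mathbb F_p .$$

**Theorem 4.2.** *If (H4) holds, then $\mathcal P_n\ne0$ for all $n$.*

*Proof.* First let $n=1$. The function $\phi^\alpha(e)=\phi(t(e))-\alpha^{-1}\phi(o(e))$ is a $\mathbb Z_p$-valued eigenform with $U_\varpi$-eigenvalue $\alpha$.

The set $\mathcal E_0$ consists of the two orientations of one edge, and one end of that edge is the vertex of $R_1$. The element $1-\zeta_p$ swaps the two ends and acts trivially on $\mathcal J_1$. Also $T(F_1)\backslash\mathcal J_1=\mathrm{Cl}(K_1)/\mathrm{Cl}(F_1)$. Therefore
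$$\alpha^{-s}\sum_{Z_{1,s}}\phi^\alpha=\frac1{2p}\sum_{\tau\in T(F_1)\backslash\mathcal J_1}\ \sum_{e\in\mathcal E_0}\phi^\alpha(\tau,e)=(1-\alpha^{-1})\,\mathcal L(E,p).\tag{4}$$
This is a unit by (H1) and (H4). So we may take $\psi_1=\phi^\alpha\bmod p$, and $\mathcal P_1\neq0$.

Now let $n$ be arbitrary. By Hilbert 90, $H^1(\Gamma,T(F))$ embeds in the kernel of $H^2(\Gamma,F^\times)\to H^2(\Gamma,K^\times)$. This kernel is killed by $2$, so it vanishes. Moreover $\mathcal J^\Gamma=\mathcal J_1$, since $K/K_1$ is unramified outside $p$. As $T(F)$ acts freely on $\mathcal J\times\mathbb P^1(F_{\mathfrak p})$, the fixed set $Z^\Gamma$ is the image of $\mathcal J_1\times\mathbb P^1(F_{1,\mathfrak p_1})$.

In the tree of $F_{\mathfrak p}$, each edge of the tree of $F_{1,\mathfrak p_1}$ is subdivided into $|\Gamma|$ pieces. The map $xI_1\mapsto xI$ sends an oriented edge to its last piece. So if $s+\frac12=|\Gamma|(s_1+\frac12)$ is large, we get a map $Z_{1,s_1}\to Z_s$ whose image is the image of $Z^\Gamma$.

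This map is injective. Indeed, by freeness, an element of $T(F)$ that carries one $\Gamma$-fixed element of $\mathcal J\times\mathcal E_s$ to another lies in $T(F)^\Gamma=T(F_1)$.

By (S) and Theorem 4.1,
$$\mathcal P_n=\alpha^{-s}\sum_{z\in Z_{1,s_1}}\psi_n(z)=c\,\alpha^{s_1-s}\,\mathcal P_1\ne0.\qquad∎$$

Next we insert the remaining primes of $m$. Let $\Sigma$ be the set of primes of $F$ that divide $m$ but not $pq$. Choose $h\in G(\mathbb A)$ as follows:

- $h_{\mathfrak p}I\in\mathcal E_s$, with $s$ large;
- for $v\in\Sigma$, the element $h_v$ represents a vertex whose maximal order meets $K_v$ in the order of conductor $v$;
- $h_v=1$ at all other places.

Put $T_h=T(\mathbb A)\cap h\,\mathcal U^pI\,h^{-1}$ and $C=T(F)\backslash T(\mathbb A)/T_h$. Note that $T(F)\cap T_h=1$.

**Corollary 4.3.** *If (H4) holds and $m$ is admissible, then $\sum_{\tau\in C}\psi_n(\tau h)\ne0$.*

*Proof.* The group $T(F_v)$ is transitive on the vertices of conductor $v$, and each of them has exactly one neighbour of conductor $1$. If $v$ is inert in $K$, all neighbours of a vertex of conductor $1$ have conductor $v$. If $v$ splits, all do except for two $T(F_v)$-translates of that vertex. So the sum equals
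$$\alpha^s\,\mathcal P_n\prod_{v\in\Sigma\text{ inert}}a_v\prod_{v\in\Sigma\text{ split}}(a_v-2).$$

Let $k_w$ be the residue field of $K$ at a prime above $v\mid\ell$. Modulo $p$, the number $\#E(k_w)$ is $-a_v^2$ in the inert case and $2-a_v$ in the split case. It is prime to $p$, because $k_w/\mathbb F_\ell(\mu_p)$ is a $p$-extension and $p\nmid\#E(\mathbb F_\ell(\mu_p))$. ∎

## 5. Reduction at the totally ramified prime

From now on assume all the hypotheses of Theorem A. The prime $q$ is inert in $K$, so $\mathfrak q=qO_F$ divides $\mathfrak n^-O_F$. The extension $L/K$ is cyclic of degree $p^n$ and totally ramified at $\mathfrak q$.

Fix an embedding $\overline{\mathbb Q}\subset\overline F_{\mathfrak q}$ and normalize $\operatorname{ord}q=1$. Over $K_{\mathfrak q}$ we have $E=\mathbb G_m/q_E^{\mathbb Z}$, and $\delta=\operatorname{ord}q_E$ is prime to $p$ by (H2). The valuation induces a $G_{K_{\mathfrak q}}$-invariant homomorphism
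$$\nu:E(\overline F_{\mathfrak q})\to\mathbb Q/\mathbb Z .$$
If a point is defined over an extension of $K_{\mathfrak q}$ with ramification index $j$, then its image under $\nu$ is killed by $j$.

### The Shimura curve

Let $B/F$ be the quaternion algebra ramified at $\mathfrak n^-O_F/\mathfrak q$ and at all real places but one. Embed $K$ in $B$. Choose a maximal compact subgroup of $B_{\mathfrak q}^\times$ containing $O_{K,\mathfrak q}^\times$, and an Iwahori subgroup $V_{\mathfrak q}$ inside it.

For sufficiently small $V^{\mathfrak q}$, let $Y/F$ be the complete Shimura curve of level $V=V^{\mathfrak q}V_{\mathfrak q}$. Let $\mathrm{pr}:Y\to Y_0$ be the projection to maximal level at $\mathfrak q$. Let $x(b)=[z_0,b]$, for $b\in\widehat B^\times$, be the CM points attached to a fixed point $z_0$ of $K^\times$. By Shimura reciprocity, $\widehat K^\times$ acts on them through $\mathrm{Gal}(K^{ab}/K)$ by left multiplication on $b$.

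Let $W$ be the completion of the maximal unramified extension of $O_{F,\mathfrak q}$. We use the following standard description of the reduction. See [Ca1], [Ja] and [CV, §3], and [DR, Bu] for $F=\mathbb Q$.

**(R1)** Over $W$, the curve $Y_0$ has a smooth model and $Y$ has a regular semistable model. The special fibre of $Y$ consists of two copies of that of $Y_0$, crossing at the supersingular points. The map $\mathrm{pr}$ is finite flat. It is an isomorphism on the first copy, and purely inseparable of degree $\mathrm N\mathfrak q$ on the second. Changes of level and translations away from $\mathfrak q$ are étale and preserve each copy.

**(R2)** There is an identification $\widehat B^{\mathfrak q}\cong\widehat D^{\mathfrak q}$, compatible with the embeddings of $K$, under which the supersingular set is equivariantly
$$D^\times\backslash\widehat D^\times/V^{\mathfrak q}R_{\mathfrak q}^\times .$$
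For $\tau\in\widehat K^\times$ and $b\in\widehat B^{\mathfrak q\times}$, the point $x(\tau b)$ reduces to the class of $\tau b$.

Take $V$ normal in the compact open group $V'$ that is given by $R^\times$ away from $\mathfrak{pq}$, by the Iwahori subgroup at $\mathfrak p$, and by $V_{\mathfrak q}$ at $\mathfrak q$.

### Slopes

At a node $y$, write the completed local ring as $W[[u,u']]/(uu'-q)$, where $u=0$ is the first copy. The points reducing to $y$ form the annulus $0<\operatorname{ord}u<1$.

Let $f:Y\to E$ be a morphism over $W[1/q]$. The annulus is simply connected as a Berkovich space, so $f$ lifts on it to a map to $\mathbb G_m$. Such a map has the form $cu^{j}(1+\xi)$ with $c\in W[1/q]^\times$, $j\in\mathbb Z$ and $|\xi|<1$. Define $\varphi_f(y)=j$. For $x$ in the annulus,
$$\nu(f(x))=\varphi_f(y)\operatorname{ord}u(x)\pmod{\mathbb Z}.\tag{5}$$

The function $\varphi_f$ is additive in $f$ and unchanged by translating $f$. So it depends only on the induced homomorphism from the Jacobian $J$ of $Y$, and it is defined for every $f\in\mathrm{Hom}_F(J,E)$. By (R1), the map $f\mapsto\varphi_f$ commutes with changes of level and with the Hecke action away from $\mathfrak q$.

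**Lemma 5.1.** *For $\tau$ and $b$ as in (R2), $\operatorname{ord}u(x(\tau b))=1/(\mathrm N\mathfrak q+1)$.*

*Proof.* The image $x_0$ of this point in $Y_0$ is fixed by $O_{K,\mathfrak q}^\times$, so it defines a $W$-section. The group $O_{K,\mathfrak q}^\times$ is transitive on $\mathbb P^1(O_F/\mathfrak q)$. So inertia permutes the $\mathrm N\mathfrak q+1$ points above $x_0$ transitively, and $\operatorname{ord}u$ takes the same value at all of them.

The sum of these values is the intersection number of $\mathrm{pr}^*x_0$ with the first copy. By the projection formula, that number is $1$. ∎

**Lemma 5.2.** *If $f\in\mathrm{Hom}_F(J,E)$ and $\varphi_f\equiv0\pmod p$, then $f\in p\,\mathrm{Hom}_F(J,E)$.*

*Proof.* Each component of $Y^{an}$ retracts onto its dual graph, and $E^{an}$ retracts onto the circle $\mathbb R/\delta\mathbb Z$. The image under $f$ of a cycle $\sum\pm y$ in the graph has winding number $\delta^{-1}\sum\pm\varphi_f(y)$. This integer is divisible by $p$, since $p\nmid\delta$.

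Hence $f$ lifts, on every geometric component, to the degree $p$ covering $\mathbb G_m/q_E^{p\mathbb Z}\to E$. The lift is algebraic by GAGA. So the map
$$f^*:H^1_{\text{ét}}(E_{\overline F},\mathbb F_p)\to H^1_{\text{ét}}(Y_{\overline F},\mathbb F_p)$$
has a nonzero kernel. The kernel is $G_F$-stable, so $f^*=0$ by Lemma 2.1. Thus $f$ kills $J[p]$. ∎

**Lemma 5.3.** *There is a morphism $\tilde f:Y\to E$ over $F$, invariant under $\widehat F^\times V'$, such that $\varphi_{\tilde f}\bmod p$ is a nonzero multiple of $\psi_n$.*

*Proof.* The space $\varinjlim_V\mathrm{Hom}_F(J,E)\otimes\mathbb Q$ is the rational representation of $\widehat B^\times$ attached to $E/F$ [YZZ, §3.2]. Its central character is trivial. Its $V'$-invariants have dimension two. On them $T_v$ acts as $a_v$, and $U_\varpi$ has characteristic polynomial $X^2-a_pX+p$.

Let $\Lambda=\mathrm{Hom}_F(J,E)^{V'}$. By (R2) and Lemma 5.2, the map $f\mapsto\varphi_f$ embeds $\Lambda\otimes\mathbb Z_p$ as a saturated sublattice of the $\mathbb Z_p$-valued functions on $X(\mathcal U^pI)$. This sublattice is therefore stable under $U_\varpi$ and contains a primitive $\alpha$-eigenvector. By Theorem 3.1(a), some $f\in\Lambda$ has $\varphi_f\equiv\psi_n$.

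The geometric components of $Y$ are defined over an abelian extension $F'/F$. The element $-1$ lies in the commutator subgroup of $\mathrm{SL}_2(\mathbb F_p)$. So there is a prime $\mathfrak l$, away from the level, that splits completely in $F'(\mu_p)$ and has $\bar\rho(\mathrm{Frob}_{\mathfrak l})=-1$.

The divisor $(T_{\mathfrak l}-\mathrm N\mathfrak l-1)x$ then has degree zero on every component. Define
$$\tilde f(x)=f\big((T_{\mathfrak l}-\mathrm N\mathfrak l-1)x\big).$$
This morphism is $\widehat F^\times V'$-invariant. It induces $(a_{\mathfrak l}-\mathrm N\mathfrak l-1)f$ on $J$, and that scalar is $-4$ modulo $p$. ∎

### The mock Heegner point

Take $h$ as in Corollary 4.3. Let $T_h'\subset T_h$ be the subgroup of index $\mathrm N\mathfrak q+1$ whose $\mathfrak q$-component is the image of $(O_{F,\mathfrak q}+\mathfrak qO_{K,\mathfrak q})^\times$. Let $H/K$ be the class field with group
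$$C'=T(F)\backslash T(\mathbb A)/T'_h .$$
Then $\tilde f(x(h))\in E(H)$. Since $T(F)\cap T_h=1$, the kernel of $C'\to C$ has order $\mathrm N\mathfrak q+1$. This kernel is the inertia group at $\mathfrak q$.

The group $\mathrm{Gal}(L/K)$ has odd order, and complex conjugation acts on it by inversion. So its characters are trivial on the ideles of $F$. They are unramified outside $pm$ and tame outside $p$. Hence $L\subset H$ once $s$ is large. Define
$$S=\mathrm{Tr}_{H/L}\,\tilde f(x(h))\in E(L).$$

**Theorem 5.4.** *The element $\nu(S)$ has exact order $p^n$. For every nontrivial character $\chi$ of $\mathrm{Gal}(L/K)$, the $\chi$-component of $S$ in $E(L)\otimes\mathbb C$ is nonzero.*

*Proof.* Since $L/K$ is totally ramified at $\mathfrak q$, the map $\mathrm{Gal}(H/L)\to C$ is surjective, with fibres of size $(\mathrm N\mathfrak q+1)/p^n$. By (5), Lemma 5.1 and (R2),
$$\nu(S)=\sum_{\tau\in\mathrm{Gal}(H/L)}\frac{\varphi_{\tilde f}(\tau h)}{\mathrm N\mathfrak q+1}=\frac1{p^n}\sum_{\tau\in C}\varphi_{\tilde f}(\tau h).$$
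The last sum is prime to $p$, by Lemma 5.3 and Corollary 4.3. This proves the first claim.

Let $L^{(j)}\subset L$ be the subfield of degree $p^j$ over $K$, and let $S_j$ be the trace of $S$ to $L^{(j)}$. Then $\nu(S_j)=p^{n-j}\nu(S)$ has order $p^j$.

Suppose that the $\chi$-component of $S$ vanishes for some $\chi$ of order $p^j>1$. Then it vanishes for all characters of that order, since they are conjugate over $\mathbb Q$. So $(\sigma-1)S_j$ is torsion, where $\sigma$ generates $\mathrm{Gal}(L^{(j)}/L^{(j-1)})$.

Now $E(L)[p]=0$, because $E(K)[p]=0$ and $L/K$ is a $p$-extension. So $aS_j\in E(L^{(j-1)})$ for some integer $a$ prime to $p$. Then $p^{j-1}$ kills $\nu(aS_j)$, a contradiction. ∎

## 6. Proof of Theorem A

We use two known results.

**(GZK)** Let $\chi$ be a finite-order character of $T(F)\backslash T(\mathbb A)$. Suppose that the image in $E$ of a CM point of $Y$, normalized by the Hodge class, has nonzero $\chi$-component. Then $L(E/K,\chi,s)$ has a simple zero at $s=1$ [YZZ, Thms. 1.2 and 1.3]. Since $E$ has no complex multiplication, the $\chi$-part of the Mordell–Weil group over the field cut out by $\chi$ has rank one, and the $\chi$-part of Ш is finite [Ne, Thm. 3.2]. Neither reference restricts the conductor of $\chi$.

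**(K)** If $L(E/K,1)\neq0$, then $E(K)$ and Ш$(E/K)$ are finite. This is Kato's theorem for abelian extensions of $\mathbb Q$ [Ka, Thm. 14.2 and Cor. 14.3].

The map $\tilde f$ differs from its Hodge normalization by a function that is constant on geometric components. On the CM points $x(\tau h)$, such a function factors through $\mathrm N_{K/F}(\tau)$. A nontrivial $\chi$ of odd order is nontrivial on the kernel of this norm, since $\chi(\tau/\bar\tau)=\chi(\tau)^2$. So the normalization does not affect $\chi$-components. By Theorem 5.4, (GZK) therefore applies to every nontrivial character of $\mathrm{Gal}(L_n/K_n)$.

The function $\varphi_{\tilde f}$ lies in the automorphic representation of $G$ attached to $E/F$, and its toric period is nonzero. Waldspurger's formula [YZZ, Thm. 1.4] gives $L(E/K_n,1)\ne0$, so (K) applies.

Summing over the characters of $\mathrm{Gal}(L_n/K_n)$ shows that $E/L_n$ has algebraic and analytic rank $p^n-1$, and that Ш$(E/L_n)$ is finite. Finiteness descends to subfields, because restriction on Ш has finite kernel.

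Taking $\chi$ faithful shows that $L(E,\rho_n,s)$ has a simple zero and that $\rho_n$ occurs once in $E(L_\infty)\otimes\mathbb C$.

Now take $\chi$ of order $p^j$, with $1\le j\le n$. Its induction to $\mathbb Q$ is the sum of the distinct twists $\rho_j\otimes\eta$ that factor through $L_n$. The total order of vanishing and the total multiplicity are both $1$, and $\rho_j$ accounts for both. So for the other twists both are $0$. By (K), both are also $0$ for the characters $\eta$.

Thus order of vanishing equals multiplicity for every irreducible Artin representation of the tower. Artin formalism gives the rank equality for every $M\subset L_\infty$. Finally, the permutation representation attached to $\mathbb Q(m^{1/p^n})$ is $1\oplus\rho_1\oplus\dots\oplus\rho_n$, so the rank over that field is $n$. ∎

## 7. Checking the hypotheses

### Proof of Theorem B

The field $\mathbb Q_3(E[3])$ contains $\Delta_E^{1/3}$. If $E[3]$ is a sum of characters, this field has $2$-power degree. Then $\Delta_E$ is a cube in $\mathbb Z_3^\times$, so $\Delta_E\equiv\pm1\pmod9$. This proves the first claim.

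For the second claim, the $L$-value is nonzero, so the root number is $+1$. Here $F_1=\mathbb Q$ and $K_1$ has class number one. So $\mathcal L(E,3)=\phi(x_0)/3$ for a single CM point $x_0$.

Let $w_y$ be the order of the unit group modulo $\pm1$ attached to a class $y$, and put $\langle\phi,\phi\rangle=\sum\phi(y)^2/w_y$. Let $f_E$ be the newform of $E$. Gross's formula, in the form [CST, Thm. 1.2], reads
$$L(E/K_1,1)=\frac{8\pi^2(f_E,f_E)}{\sqrt3}\cdot\frac{\mathcal L(E,3)^2}{\langle\phi,\phi\rangle}.$$
The Manin constant is prime to $3$ [Ma, Cor. 4.1], and $E$ has no $3$-isogeny. So up to a $3$-adic unit, $8\pi^2(f_E,f_E)$ equals $d_E\int|\omega\wedge\bar\omega|$, where $d_E$ is the modular degree. Since $\mathcal L(E,3)$ is an integer by (4), it suffices to prove
$$\operatorname{ord}_3\langle\phi,\phi\rangle\le\operatorname{ord}_3d_E .$$

Let $r_E$ be the congruence number of $f_E$. Then $\operatorname{ord}_3r_E=\operatorname{ord}_3d_E$ [ARS, Thm. 2.1], and $r_E$ times the idempotent of $f_E$ lies in the integral Hecke algebra. So for every integral divisor $z$ of degree zero on the class set, the divisor
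$$\frac{r_E\,\phi(z)}{\langle\phi,\phi\rangle}\sum_y\frac{\phi(y)}{w_y}[y]$$
is integral. Since $E[3]$ is irreducible, $\phi$ is not constant modulo $3$. So we can choose $z$ with $3\nmid\phi(z)$. Some $\phi(y)$ is also prime to $3$, and the inequality follows. ∎

### Proof of Corollary C(1)

Here $N=11$, $\Delta_E=-11$ and $a_3=-1$. So (H1) and (H2) hold, and (H3) holds by Theorem B. The prime $11$ generates $(\mathbb Z/9)^\times$.

The definite algebra of discriminant $11$ has two ideal classes, of weights $2$ and $3$. Orthogonality to the constants gives $\phi=\pm(2,-3)$. The CM point is the class of weight $3$, so $\mathcal L(E,3)=\pm1$. Theorem A applies with $m=11$. ∎

### Proof of Corollary C(2)

Here $N=21$, $\Delta_E=-63$, $a_2=-1$ and $a_5=-2$. So (H1)–(H3) hold for $p=5$. The prime $3$ generates $(\mathbb Z/25)^\times$. It remains to check (H4).

The field $F_1=\mathbb Q(\sqrt5)$ has narrow class number one, and $K_1$ has class number one. We have $\mathfrak n^-=(3)(7)$, so the root number is $+1$.

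*The class set.* The fields $F_1(\sqrt{-1})$ and $F_1(\sqrt{-3})$ are split at $(7)$, so they do not embed in $D_1$. Hence every unit group modulo $O_{F_1}^\times$ has order $1$ or $5$. The mass is $8\cdot48/60=32/5$. By Eichler's formula, $\mathbb Z[\zeta_5]$ has four classes of optimal embeddings, two for each ideal class of weight $5$. So there are two classes of weight $5$ and six of weight $1$.

The Atkin–Lehner involution at $(3)$ has no fixed class, since a fixed class would give an embedding of $F_1(\sqrt{-3})$. The involution fixes $\phi$, because $E$ has split multiplicative reduction at $(3)$. So $\phi$ descends to four points $x_0,\dots,x_3$ of weights $5,1,1,1$. Writing $\phi_i=\phi(x_i)$, we have
$$\mathcal L(E,5)=\phi_0/5,\qquad \phi_0/5+\phi_1+\phi_2+\phi_3=0 .$$

*The Brandt matrix at $(2)$.* Let $(b_{ij})$ be the matrix of $T_{(2)}$ on these four points. Its row sums are $5$, and its graph is connected by strong approximation. It satisfies $b_{ij}/w_i=b_{ji}/w_j$. The eigenvalue of $\phi$ is $a_2^2-4=-3$.

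The unit $\zeta_5$ permutes the five neighbours of $x_0$ transitively. So we may number the points so that $b_{01}=5$. Then $b_{10}=1$ and $b_{00}=b_{20}=b_{30}=0$.

Suppose that $5\mid\mathcal L(E,5)$, that is, $25\mid\phi_0$.

- Row $0$ gives $5\phi_1=-3\phi_0$, so $5\mid\phi_1$. By primitivity, $\phi_2\equiv-\phi_3\not\equiv0\pmod5$.
- Row $1$ then gives $b_{12}\equiv b_{13}\pmod 5$. So $b_{12}=b_{13}=b$ and $b_{11}=4-2b$. By connectedness, $b\in\{1,2\}$.
- The row sums give $b_{22}=b_{33}$ and $b_{22}+b_{23}=5-b$. Subtracting the eigenvalue equations in rows $2$ and $3$ gives $b_{22}-b_{23}=-3$.

Hence $2b_{22}=2-b$. So $b=2$, and every diagonal entry vanishes.

On the other hand, let $\epsilon=(1+\sqrt5)/2$. The polynomial $X^2-\epsilon X+2$ has totally negative discriminant $\epsilon-7$. Its norm is $41$, a nonresidue modulo both $3$ and $7$. So the splitting field is inert at $(3)$ and $(7)$, and it embeds in $D_1$. A root then lies in some maximal order and has reduced norm $2$. This gives a nonzero diagonal entry, a contradiction.

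So $5\nmid\mathcal L(E,5)$, and Theorem A applies with $m=3$. ∎
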